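\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheoremstyle{dash}{1em}{1em}{\itshape}{}{\bfseries}{. ---}{0.5em}{}
\theoremstyle{dash}
\newtheorem{IntroTheorem}{Theorem}
\swapnumbers
\newtheorem{Theorem}[subsection]{Theorem}
\newtheorem{Lemma}[subsection]{Lemma}
\newtheorem{Proposition}[subsection]{Proposition}
\newtheorem{Corollary}[subsection]{Corollary}
\setlist[enumerate,1]{label={\upshape(\roman*)}}

\newcommand{\parref}[1]{\textbf{\ref{#1}}}
\newcommand{\subsectiondash}[1]{\subsection{#1}\textbf{---}\;}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\Ga}{\mathbf{G}_a}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\HH}{\mathrm{H}}
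\newcommand{\perf}{\mathrm{perf}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sing}{Sing}

\title{A new irreducible symplectic variety in characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
In characteristic \(2\), the Cayley plane in \(\PP^{26}\) is tangent to a
suitably placed Fermat cubic along a smooth eightfold, on which the finite
simple group \({}^2\mathrm{E}_6(2)\) acts. This eightfold is shown to be an
irreducible symplectic variety: it is simply connected, and its space of
\(2\)-forms is spanned by a closed nondegenerate form. It has the same
\(h^{i,0}\) and \(\chi(\sO)\) as a complex hyperk\"ahler eightfold, but its second
Betti number is \(1\). It therefore belongs to none of the known deformation
types, and no deformation of it lifts to a projective variety in characteristic
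zero. All of its Betti and Chern numbers are computed.
\end{abstract}
\maketitle

\section*{Introduction}
The variety studied here is the locus along which the Cayley plane is tangent to
a cubic hypersurface. Let \(\kk\) be an algebraically closed field of
characteristic \(2\), and let \(Y \subset \PP^{26}\) be the Cayley plane, the
closed orbit of the group \(\mathrm{E}_6\) in the projective space of its
\(27\)-dimensional representation. Index the coordinates \(p_\mu\) by the weights
of this representation, write \(w_0\) for the longest element of the Weyl group,
and set
\[
X \coloneqq \Sing(Y \cap Z)_{\mathrm{red}}
\quad\text{where}\quad
Z \coloneqq \Big\{\sum\nolimits_\mu p_\mu^2\, p_{w_0\mu} = 0\Big\} \subset \PP^{26}.
\]
The cubic \(Z\) is a smooth \emph{\(q\)-bic hypersurface} with \(q = 2\) in the
sense of Cheng \cite{Cheng}, so it is the Fermat cubic in other coordinates.

A smooth projective variety is \emph{irreducible symplectic} if its \'etale
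fundamental group is trivial and its space of global \(2\)-forms is spanned by a
closed, everywhere nondegenerate form: see \cite{FL} and
\cite[Definition 2.1]{FHL}. Over the complex numbers, these are the projective
hyperk\"ahler manifolds, and examples are notoriously scarce. The known
deformation types are the two series of Beauville \cite{Beauville} and the two
examples of O'Grady \cite{OG10,OG6}. In positive characteristic, the
higher-dimensional examples in the literature are, as far as I know, all versions
of these same four. This article shows that the list is incomplete there.

The construction starts from the Fano schemes of \(q\)-bic hypersurfaces. Cheng
relates these to Deligne--Lusztig varieties, computes their tangent bundles, and
proposes those with trivial canonical bundle for further study. For the scheme of
lines in a smooth \(q\)-bic fourfold, his computation expresses the tangent
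bundle as a tensor product of two bundles of rank \(2\). The determinant is then
a nondegenerate quadratic form on tangent vectors, with values in \(\sO(2-q)\).
When \(q = 2\), this line bundle is trivial, and the polar form of a quadratic
form is alternating. This produces a symplectic form, the counterpart of that of
Beauville and Donagi \cite{BD}. The argument uses little more than the fact that
the Grassmannian \(\mathbf{G}(2,6)\) is a Severi variety, and it applies equally
to the largest Severi variety, the Cayley plane:

\begin{IntroTheorem}\label{theorem-symplectic}
The variety \(X\) is an irreducible symplectic variety of dimension \(8\),
defined over \(\FF_2\). Moreover,
\begin{enumerate}
\item \(\HH^0(X,\Omega^i_X)\) has dimension \(1\) for even \(i\) and \(0\) for
odd \(i\), where \(0 \leq i \leq 8\);
\item \(X\) is purely inseparably unirational, and \(\HH^1(X,\sO_X) = 0\); and
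\item the simple group \({}^2\mathrm{E}_6(2)\) acts faithfully on \(X\) and
preserves its symplectic form.
\end{enumerate}
\end{IntroTheorem}

This combines \parref{setup-smooth}, \parref{forms-symplectic},
\parref{forms-all}, \parref{unirational-main}, and \parref{unirational-pi1}.
The symplectic form is easy to write down, and the main work is to show that it is
unique and that \(X\) is simply connected. Both proofs use the affine equations
\parref{setup-equations}, an octonionic version of the supersingular elliptic
curve \(y^2 + y = x^3\).

The numerical invariants of \(X\) distinguish it from every known example:

\begin{IntroTheorem}\label{theorem-invariants}
The odd Betti numbers of \(X\) vanish, and
\[
b_0 = b_2 = 1, \qquad b_4 = b_6 = 1939, \qquad b_8 = 50560.
\]
The Picard group of \(X\) is generated by \(\sO_X(1)\), which has degree
\(5040\), and
\[
\chi(X,\sO_X(m)) = \tfrac{1}{8}(m^2+2)(m^2+5)(m^4+7m^2+4).
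\]
In particular, \(\chi(X,\sO_X) = 5\).
\end{IntroTheorem}

See \parref{betti-main}, \parref{betti-picard}, and \parref{chern-numbers}.
A complex hyperk\"ahler manifold has \(b_2 \geq 3\). Here, the symplectic form is
accounted for by torsion in crystalline cohomology: see \parref{betti-picard}.
In other respects, \(X\) imitates the complex case closely. The value
\(\chi(\sO) = 5\) is that of every hyperk\"ahler eightfold, and the Betti numbers
satisfy Salamon's relation \cite{Salamon} for such manifolds,
\[
2b_8 = 8b_6 + 44b_4 + 104b_2 + 188.
\]
These invariants cannot occur in characteristic zero:

\begin{IntroTheorem}\label{theorem-lifting}
Let \(\mathcal{X} \to S\) be a smooth projective morphism to a connected
Noetherian scheme. If \(X\) is one of its geometric fibres, then \(S\) has no
point of characteristic zero.
\end{IntroTheorem}

This is proved in \parref{chern-lifting}. Thus \(X\) is not deformation
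equivalent to the reduction of any complex hyperk\"ahler variety, known or
unknown; by the same token, it gives no new complex example. I have not
determined the individual numbers \(h^{0,i}\) for \(2 \leq i \leq 6\), nor
whether \(X\) is rigid.

\medskip
\noindent\textbf{Relations with other works. --- }
The description of \(\sT_X\) follows that for Fano schemes in
\cite[\S2]{Cheng}, and the unirationality proof iterates the substitution that
Shioda \cite{Shioda} used for Fermat surfaces. For the three smaller Severi
varieties, the same construction gives the Fermat cubic curve, the K3 surface of
Dolgachev and Kond\=o \cite{DK}, and the variety of lines in the Fermat cubic
fourfold. Deligne--Lusztig varieties with trivial canonical bundle appear in the
work of G\"ortz and Schr\"oer \cite{GS} on surfaces, and related geometry appears
in Ekedahl's analysis \cite{Ekedahl} of Hirokado's non-liftable Calabi--Yau
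threefold \cite{Hirokado}. Iliev and Manivel \cite{IM} relate the magic square to
complex hyperk\"ahler fourfolds in a different way.

The known deformation types are studied in positive characteristic in
\cite{FL,Yang,FHL}. Theorem \ref{theorem-symplectic} verifies for \(X\) the
unirationality predicted by \cite[Conjecture A]{FL}. Srivastava
\cite{Srivastava} observed that supersingular Enriques surfaces in characteristic
\(2\) also meet the definition of irreducible symplectic. These surfaces do lift
to characteristic zero, and she shows that their Hilbert schemes of two or more
points do not meet the definition.

\medskip
\noindent\textbf{Outline. --- }
Section \parref{section-setup} constructs \(X\) and finds its affine equations.
Differential forms are treated in \S\parref{section-forms}, and unirationality
and the fundamental group in \S\parref{section-unirational}. The Betti numbers
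come from Deligne--Lusztig theory in \S\parref{section-betti}. They fix the
normalization of the Chern numbers in \S\parref{section-chern}, which in turn
obstruct lifting.

\section{Setup}\label{section-setup}
This Section constructs \(X\) inside a flag variety in
\parref{setup-definition}, matches it with the variety of the Introduction in
\parref{setup-tangency}, and gives equations for a dense open subset in
\parref{setup-equations}. Throughout, \(\kk\) is algebraically closed of
characteristic \(2\), and \(\PP V\) is the space of lines in \(V\).

\subsectiondash{Roots}\label{setup-roots}
Realize the root system \(\mathrm{E}_6\) in the Euclidean space spanned by
\(\varepsilon, e_0, \ldots, e_5\), where \(\sum e_i = 0\),
\((e_i,e_j) = \delta_{ij} - \frac16\), \((\varepsilon,e_i) = 0\), and
\((\varepsilon,\varepsilon) = \frac12\). The positive roots are \(e_i - e_j\) for
\(i < j\), \(\varepsilon + e_i + e_j + e_k\) for \(i<j<k\), and
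\(2\varepsilon\). The simple roots, numbered as in Bourbaki, are
\[
(\alpha_1,\alpha_3,\alpha_4,\alpha_5,\alpha_6) = (e_0 - e_1,\ldots,e_4 - e_5)
\quad\text{and}\quad
\alpha_2 = \varepsilon + e_3 + e_4 + e_5.
\]
Write \(\omega_i\) for the fundamental weights, \(W\) for the Weyl group, and
\(i' \coloneqq 5-i\). The diagram involution \(\tau = -w_0\) fixes
\(\varepsilon\) and sends \(e_i\) to \(-e_{i'}\).

Let \(\Phi_{mn}\) be the set of roots in which \(\alpha_1\) and \(\alpha_6\) have
coefficients \(m\) and \(n\). With \(i \neq j\) ranging over \(\{1,2,3,4\}\),
\begin{align*}
\Phi_{10} & = \{e_0 - e_i,\ \varepsilon + e_0 + e_i + e_5\}, \\
\Phi_{01} & = \{e_i - e_5,\ \varepsilon - e_0 - e_i - e_5\}, \\
\Phi_{11} & = \{e_0 - e_5,\ \varepsilon + e_0 + e_i + e_j,\ 2\varepsilon\}.
\end{align*}
Each set has eight elements. The two roots in \(\Phi_{10}\) with a given index
\(i\) add up to
\[
\kappa \coloneqq \varepsilon + 2e_0 + e_5 = 2\omega_1 - \omega_6.
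\]

\subsectiondash{Groups}\label{setup-groups}
Let \(G\) be the simply connected Chevalley group of type \(\mathrm{E}_6\), with
maximal torus \(T\), Borel subgroup \(B\), and root homomorphisms
\(\theta_\alpha \colon \Ga \to G\), all defined over \(\FF_2\). There are no
signs in characteristic \(2\): the commutator of \(\theta_\alpha(c)\) and
\(\theta_\gamma(d)\) is \(\theta_{\alpha+\gamma}(cd)\) whenever
\(\alpha+\gamma\) is a root. Let \(F \colon G \to G\) be the twisted Frobenius
endomorphism
\[
F(\theta_\alpha(c)) = \theta_{\tau\alpha}(c^2).
\]
Its differential vanishes, and \(\lambda \circ F = 2\tau\lambda\) for every
character \(\lambda\) of \(T\). The finite group \(G^F\) is perfect, and its
quotient by its centre is the simple group \({}^2\mathrm{E}_6(2)\): see
\cite[Theorem 24.17]{MT}.

Let \(P\) and \(P' = F(P)\) be the maximal parabolic subgroups containing \(B\)
that omit \(\alpha_1\) and \(\alpha_6\), respectively, and set
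\(Q \coloneqq P \cap P'\). The varieties \(Y \coloneqq G/P\) and
\(Y' \coloneqq G/P'\) have dimension \(16\). The projections
\[
Y \xleftarrow{\;\pi\;} G/Q \xrightarrow{\;\pi'\;} Y'
\]
embed \(G/Q\) in \(Y \times Y'\), and their fibres are smooth quadrics of
dimension \(8\). A \(Q\)-module \(M\) determines the vector bundle
\(G \times^Q M\) on \(G/Q\). For example, the character \(\omega_1\) gives
\(\pi^*\sO_Y(-1)\), and the quotient of Lie algebras
\(\mathfrak{p}'/\mathfrak{q}\), whose set of weights is \(-\Phi_{10}\), gives the
relative tangent bundle of \(\pi'\).

\subsectiondash{The eightfold}\label{setup-definition}
Write \(F \colon Y \to Y'\) also for the morphism \(gP \mapsto F(g)P'\). Define
\(X\) to be the scheme-theoretic equalizer of \(\pi'\) and \(F \circ \pi\):
\[
X \coloneqq \{gQ \in G/Q \mid g^{-1}F(g) \in P'\}.
\]
This is defined over \(\FF_2\), is stable under \(G^F\), and contains the base
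point \(o \coloneqq Q/Q\). It is the intersection of \(G/Q\) with the graph of
\(F\) in \(Y \times Y'\), so \(\pi\) embeds it in \(Y\) as the generalized
Deligne--Lusztig variety \(\{gP \mid g^{-1}F(g) \in PP'\}\).

\begin{Proposition}\label{setup-smooth}
The scheme \(X\) is smooth, projective, and irreducible of dimension \(8\). Its
tangent bundle is the restriction of \(G \times^Q (\mathfrak{p}'/\mathfrak{q})\).
\end{Proposition}

\begin{proof}
The morphism \(\pi'\) is smooth and \(F \circ \pi\) has zero differential. So
\((\pi', F \circ \pi)\) is transverse to the diagonal of \(Y' \times Y'\), and
\(X\) is smooth with \(\sT_X = \ker(d\pi')\rvert_X\).

By \cite{BR}, for a set \(I\) of simple roots, the variety
\(\{gP_I \mid g^{-1}F(g) \in P_I F(P_I)\}\) is irreducible if and only if \(I\)
is contained in no proper \(\tau\)-stable set of simple roots. This holds here,
since \(I\) omits only \(\alpha_1\).
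\end{proof}

\subsectiondash{The \texorpdfstring{\(q\)}{q}-bic form}\label{setup-qbic}
Let \(V\) be the minuscule representation with highest weight \(\omega_1\). It
has a weight basis \(v_\mu\) with
\(\theta_\alpha(c)v_\mu = v_\mu + cv_{\mu+\alpha}\), where \(v_\nu \coloneqq 0\)
if \(\nu\) is not a weight. The varieties \(Y \subset \PP V\) and
\(Y' \subset \PP V^\vee\) are the orbits of \([v_{\omega_1}]\) and
\([p_{-\omega_6}]\), where the \(p_\mu\) form the dual basis. Set
\[
\beta(v,v') \coloneqq \sum\nolimits_\mu p_\mu(v)^2\, p_{w_0\mu}(v').
\]
This is a nonsingular \(q\)-bic form with \(q = 2\). It defines the cubic \(Z\),
whose tangent hyperplane at \([v]\) is the kernel of \(\beta(v,-)\).

\begin{Lemma}\label{setup-tangency}
The subvariety \(X \subset Y\) is the set of singular points of \(Y \cap Z\).
\end{Lemma}

\begin{proof}
First, \(\beta(gv,F(g)v') = \beta(v,v')\) for all \(g \in G\). Indeed, take
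\(g = \theta_\alpha(c)\) and basis vectors \(v\) and \(v'\). The two terms in
\(c^2\) cancel, and there is no term in \(c^4\) because two weights of \(V\)
never differ by \(2\alpha\). Since \(\beta(v_{\omega_1},-) = p_{-\omega_6}\), it
follows that \(F \colon Y \to Y'\) sends \([v]\) to \([\beta(v,-)]\).

It remains to see that a hyperplane \(H \in Y'\) contains the embedded tangent
space of \(Y\) at \(y\) if and only if \((y,H) \in G/Q\). By the Bruhat
decomposition, assume that \(y = [v_\mu]\) and \(H = [p_{-\omega_6}]\). Inner
products of weights of \(V\) take the values \(\frac43\), \(\frac13\), and
\(-\frac23\), and the tangent space is spanned by the \(v_\nu\) with
\((\mu,\nu) > 0\). So \(H\) contains it if and only if
\((\mu,\omega_6) = \frac23\). The weights with this property form the orbit of
\(\omega_1\) under the Weyl group of \(P'\), as required.
\end{proof}

\subsectiondash{Coordinates}\label{setup-coordinates}
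Let \(U_{mn} \cong \Ga^8\) be generated by the root subgroups for
\(-\Phi_{mn}\). Their product \(U\) is the unipotent radical of the parabolic
opposite to \(Q\). The subgroup \(U_{11}\) is central in \(U\), and the
commutator is a bilinear map
\[
\star \colon U_{10} \times U_{01} \to U_{11},
\qquad
(x \star x')_\delta = \sum\nolimits_{\alpha + \gamma = \delta} x_\alpha x'_\gamma.
\]
Following the order of the roots in \parref{setup-roots}, write
\(x = (a_i,b_i)\) for the coordinates on \(U_{10}\) and \(y = (s,z_{ij},t)\) for
those on \(U_{11}\), with \(z_{ij} = z_{ji}\). Then \((x,y) \mapsto xyP\) gives
coordinates on the big cell of \(Y\). Let \(X^\circ \coloneqq X \cap UQ/Q\), an
open neighbourhood of \(o\).

\begin{Proposition}\label{setup-equations}
In the coordinates \((x,y)\), the scheme \(X^\circ\) is defined by
\(y + F(y) = x \star F(x)\). That is, with \(\{i,j,k,l\} = \{1,2,3,4\}\) in the
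second line,
\begin{gather*}
s^2 + s = \sum\nolimits_{i=1}^4 a_i a_{i'}^2,
\qquad\qquad
t^2 + t = \sum\nolimits_{i=1}^4 b_i b_{i'}^2, \\
z_{k'l'}^2 + z_{ij} = b_i a_{j'}^2 + b_j a_{i'}^2 + a_k b_{l'}^2 + a_l b_{k'}^2.
\end{gather*}
In particular, \(x \colon X^\circ \to \mathbf{A}^8\) is a Galois \'etale cover
with group \(U_{11}^F\).
\end{Proposition}

\begin{proof}
Write \(g \in U\) as \(xyx'\) with \(x' \in U_{01}\). Since
\(U \cap P' = U_{10}\), the point \(gQ\) lies in \(X\) if and only if
\(gU_{10} = F(g)U_{10}\). As \(F\) exchanges \(U_{10}\) and \(U_{01}\), these
cosets are \(x' \cdot (y + x \star x') \cdot U_{10}\) and
\(F(x) \cdot F(y) \cdot U_{10}\). They agree exactly when \(x' = F(x)\) and
\(y + F(y) = x \star F(x)\). The explicit form is read off from
\parref{setup-roots}.
\end{proof}

\section{Differential forms}\label{section-forms}
The symplectic form is constructed in \parref{forms-symplectic}, and the rest of
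this Section determines all global forms. The key step is
\parref{forms-constant}: a global form has constant coefficients in the
coordinates \(x\). This is proved by comparing \(X^\circ\) with an opposite
chart, for which \(o\) is a point at infinity.

\begin{Proposition}\label{forms-symplectic}
There is a closed, everywhere nondegenerate, \(G^F\)-invariant \(2\)-form
\(\sigma\) on \(X\) such that
\[
\sigma\rvert_{X^\circ} = \sum\nolimits_{i=1}^4 da_i \wedge db_i.
\]
The group \({}^2\mathrm{E}_6(2)\) acts faithfully on \(X\).
\end{Proposition}

\begin{proof}
The tangent space to a smooth quadric at an isotropic line \(\Lambda\) is
\(\operatorname{Hom}(\Lambda,\Lambda^\perp/\Lambda)\). Applying this to \(P'/Q\)
gives a nondegenerate quadratic form \(\nu\) on \(\mathfrak{p}'/\mathfrak{q}\),
defined over \(\FF_2\), which \(Q\) preserves up to a character. The weights of
\(\mathfrak{p}'/\mathfrak{q}\) add up to \(-4\kappa\), so this character is
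\(-\kappa\). Therefore \(\nu = \sum a_ib_i\), and
\(\nu(r\xi) = \kappa(r)^{-1}\nu(\xi)\) for \(r \in Q\).

On the \(Q\)-torsor \(\{g \mid g^{-1}F(g) \in P'\}\) over \(X\), consider the
invertible function \(\delta(g) \coloneqq \omega_6(g^{-1}F(g))\). It is invariant
under left translation by \(G^F\), and for \(r \in Q\),
\[
\delta(gr) = \omega_6(r)^{-1}\,\delta(g)\,\omega_1(r)^2 = \kappa(r)\,\delta(g).
\]
By \parref{setup-smooth}, the rule \([g,\xi] \mapsto \delta(g)^{-1}\nu(\xi)\) is
then a well-defined \(G^F\)-invariant quadratic form \(\sT_X \to \sO_X\). Let
\(\sigma\) be its polar form. This is nondegenerate, and it is alternating because
the characteristic is \(2\).

Over \(X^\circ\), take \(g \in U\). Then \(\delta(g) = 1\), and
\(dx([g,\xi]) = \xi\) because \(x \colon U \to U_{10}\) is a homomorphism. This
gives the formula for \(\sigma\), and hence \(d\sigma = 0\). Finally, the centre
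of \(G^F\) acts trivially on \(X\) and \(U_{11}^F\) does not, so the simple
quotient acts faithfully.
\end{proof}

The divided powers \(\sigma^{[j]}\) are global forms as well. On \(X^\circ\),
\[
\sigma^{[j]} = \sum\nolimits_{\#I = j} \bigwedge\nolimits_{i \in I} da_i \wedge db_i.
\]

\subsectiondash{The opposite chart}\label{forms-opposite}
Choose \(n \in G^F\) representing \(w_0\), and let
\(\tilde{x} \coloneqq x \circ n^{-1}\). This is a tuple of eight rational
functions on \(Y\), which restrict to \'etale coordinates on \(nX^\circ\).

The linear map \(L_x \coloneqq (x \star -) \colon U_{01} \to U_{11}\) is
invertible for general \(x\): it is a permutation matrix when \(a_1 = b_1 = 1\)
and the other coordinates vanish. So
\[
\zeta \coloneqq L_x^{-1}(y)
\]
is a tuple of eight rational functions on \(Y\), and \(\kk(Y) = \kk(x,\zeta)\).
The point with coordinates \((x,\zeta)\) is \(\zeta xP\), where \(\zeta\) is
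viewed in \(U_{01} \subset P\).

\begin{Lemma}\label{forms-inversion}
The components of \(\tilde{x}\) are homogeneous rational functions of degree
\(-1\) in \(\zeta\) alone.
\end{Lemma}

\begin{proof}
Let \(R\) be the unipotent radical of \(P\). The group
\(n^{-1}Rn = U_{01}U_{11}\) acts on the big cell of \(Y\), fixes \(x\), and
contains all translations of \(y\). So its field of invariants is \(\kk(x)\),
and \(\kk(Y)^R = \kk(\tilde{x})\).

The closure of a general fibre of \(\zeta\) is the quadric \(\zeta P'P/P\). This
is stable under \(R\), since \(\zeta \in P\) normalizes \(R\) and
\(R \subset P'\). Thus \(\kk(\zeta) \subseteq \kk(\tilde{x})\). Both fields have
transcendence degree \(8\), and \(\kk(\zeta)\) is algebraically closed in
\(\kk(x,\zeta)\), so they are equal.

Finally, grade \(T\)-eigenfunctions by the coefficient of \(\alpha_6\) in their
weight. Then \(x\) has degree \(0\), while \(y\) and \(\zeta\) have degree
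\(1\). The component \(\tilde{x}_\alpha\) has weight \(w_0\alpha = -\tau\alpha\),
and so has degree \(-1\).
\end{proof}

Let \(\ord\) be the discrete valuation of \(\kk(X)\) given by order of vanishing
at \(o\), and let \(A\) be its valuation ring. The components of \(x\) are
regular parameters at \(o\). Bounds on the order of a tuple refer to each of its
components.

\begin{Lemma}\label{forms-estimates}
With this notation,
\begin{enumerate}
\item every regular function on \(nX^\circ\) that lies in \(A\) is constant; and
\item the Jacobian matrix \(\partial\tilde{x}/\partial x\), computed on \(X\),
lies in \(\mathrm{GL}_8(A)\).
\end{enumerate}
\end{Lemma}

\begin{proof}
Since \(y\) vanishes at \(o\), the equation \(y = x \star F(x) + F(y)\) gives
\(\ord y \geq 3\), and so \(\ord F(y) \geq 6\). The entries of \(L_x^{-1}\) are
homogeneous of degree \(-1\) in \(x\). Therefore, on \(X\),
\[
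\zeta = F(x) + \eta
\quad\text{where}\quad
\eta \coloneqq L_x^{-1}F(y)
\quad\text{and}\quad
\ord\eta \geq 5.
\]
The components of \(F(x)\) are the squares of those of \(x\). It follows that a
nonzero homogeneous polynomial of degree \(d\) in \(\zeta\) restricts to a
function of order exactly \(2d\) on \(X\). The same then holds for homogeneous
rational functions. By \parref{forms-inversion}, this gives
\(\ord\varphi(\tilde{x}) = -2\deg\varphi\) for every nonzero polynomial
\(\varphi\). In particular, \(\kk[\tilde{x}] \cap A = \kk\).

For (i), the Galois group \(nU_{11}^Fn^{-1}\) of
\(\tilde{x} \colon nX^\circ \to \mathbf{A}^8\) is contained in \(Q\), so it fixes
\(o\) and preserves \(A\). If \(f \in A\) is regular on \(nX^\circ\), then the
elementary symmetric functions of its conjugates lie in
\(\kk[\tilde{x}] \cap A = \kk\). Thus \(f\) is constant.

For (ii), the derivative of \(F(x)\) vanishes, so the chain rule gives
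\[
\frac{\partial\tilde{x}}{\partial x} =
\frac{\partial\tilde{x}}{\partial\zeta} \cdot \frac{\partial\eta}{\partial x}.
\]
The first factor is homogeneous of degree \(-2\) in \(\zeta\), so it has order at
least \(-4\). The second has order at least \(4\), because a vector field that is
regular at \(o\) lowers order by at most \(1\). So the product has entries in
\(A\). Its determinant is \(1\) because \(\sigma^{[4]}\) is invariant under
\(n\).
\end{proof}

\begin{Corollary}\label{forms-constant}
Every global differential form on \(X\) has constant coefficients with respect to
the \(da_i\) and \(db_i\) on \(X^\circ\), and is invariant under \(G^F\).
\end{Corollary}

\begin{proof}
A global form has coefficients in \(A\) with respect to \(dx\), and hence with
respect to \(d\tilde{x}\) by \parref{forms-estimates}(ii). The latter
coefficients are regular on \(nX^\circ\), so they are constant by
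\parref{forms-estimates}(i). Translating by \(n\) gives the first statement.

The group \(U^F\) acts on the coordinates \(x\) by translations, so it fixes every
global form. The kernel of the action of \(G^F\) on global forms is thus a
noncentral normal subgroup, and so is all of \(G^F\).
\end{proof}

\subsectiondash{A line}\label{forms-line}
The roots \(\pm\alpha_1\) and \(\pm\alpha_6\) generate a subgroup
\(\mathrm{SL}_2 \times \mathrm{SL}_2\) of \(G\), whose factors are exchanged by
\(F\). Its orbit through \(o\) in \(G/Q\) is \(\PP^1 \times \PP^1\), and this
meets \(X\) in the graph \(C \cong \PP^1\) of Frobenius. The line bundle attached
to a character \(\lambda\) has degree \(-(\lambda,\alpha_1+2\alpha_6)\) on \(C\).
In particular, \(\sO_X(1)\) has degree \(1\), so \(C\) is a line.

The unipotent radical of \(Q\) acts trivially on \(\mathfrak{p}'/\mathfrak{q}\),
so the weight decomposition at \(o\) extends to a splitting of
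\(\Omega^1_X\rvert_C\) into line bundles. Those through
\(da_1,\ldots,da_4\) have degrees \(-2,-1,-1,1\), and those through
\(db_1,\ldots,db_4\) have the opposite degrees.

\begin{Theorem}\label{forms-all}
The forms \(1, \sigma, \sigma^{[2]}, \sigma^{[3]}, \sigma^{[4]}\) are a basis of
\(\bigoplus_i \HH^0(X,\Omega_X^i)\).
\end{Theorem}

\begin{proof}
By \parref{forms-constant}, a global form is determined by its value at \(o\),
and this value is invariant under \(G^F \cap Q\). That group contains
representatives, defined over \(\FF_2\), of the elements
\(s_{\alpha_3}s_{\alpha_5}\), \(s_{\alpha_4}\), and \(s_{\alpha_2}\) of \(W\).
They permute the cotangent vectors \(da_i\) and \(db_i\) at \(o\). The first two
act on indices by \((12)(34)\) and \((23)\), and the third exchanges \(da_3\)
with \(db_4\) and \(da_4\) with \(db_3\). Let \(\Sigma\) be the group of
permutations they generate.

Attach to the monomial \(da_I \wedge db_J\) the vector
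\(m \coloneqq \mathbf{1}_I - \mathbf{1}_J \in \ZZ^4\). The group \(\Sigma\) acts
on these vectors by signed permutations, with no nonzero invariant vector. Suppose
that \(da_I \wedge db_J\) occurs in a global form. By \parref{forms-line}, it
spans the fibre of a summand over \(C\) of degree \(-m \cdot c\), where
\(c \coloneqq (2,1,1,-1)\). This summand has a nonzero section, so
\(m \cdot c \leq 0\).

The same inequality holds throughout the \(\Sigma\)-orbit of \(m\). That orbit
sums to zero, so all the inequalities are equalities. Thus \(m\) is orthogonal to
the orbit of \(c\), which contains the linearly independent vectors
\[
(2,1,1,-1), \quad (1,2,-1,1), \quad (1,-1,2,1), \quad (1,-1,-1,-2).
\]
So \(m = 0\) and \(I = J\). Finally, \(\Sigma\) permutes the four forms
\(da_i \wedge db_i\) through the full symmetric group, so the coefficient of
\(da_I \wedge db_I\) depends only on \(\#I\).
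\end{proof}

\section{Unirationality and simple connectedness}\label{section-unirational}
This Section shows that, after passing to perfect closures, the equations
\parref{setup-equations} can be solved one block at a time. Simple connectedness
follows in \parref{unirational-pi1}. The basic step is a version of the
substitution in \cite{Shioda}:

\begin{Lemma}\label{unirational-step}
Let \(M_0 \subset M\) be perfect fields of characteristic \(2\), let
\(u \in M\) be transcendental over \(M_0\), let \(g \in M\), and let
\(f \in M_0[\lambda]\) be a nonzero additive polynomial. Suppose that
\[
t^2 + t = uf(\lambda)^2 + u^2f(\lambda) + g
\]
in an extension of \(M(\lambda)\). Then \(M(\lambda,t) = M(t')\) for some \(t'\).
\end{Lemma}

\begin{proof}
Write \(f = \sum f_i\lambda^{2^i}\). Modulo polynomials of the form
\(\varphi^2 + \varphi\) with \(\varphi \in M[\lambda]\), the right-hand side is
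congruent to \(c\lambda + g\), where
\[
c \coloneqq \sum\nolimits_i \big(f_i\,(u^{1/2} + u^2)\big)^{1/2^i}.
\]
If \(i\) is minimal with \(f_i \neq 0\), then the highest power of \(u\) in this
sum is \(u^{2/2^i}\), and it occurs only once. So \(c \neq 0\). For suitable
\(\varphi\), the element \(t' \coloneqq t + \varphi(\lambda)\) satisfies
\(t'^2 + t' = c\lambda + g\). Thus \(M(t')\) contains \(\lambda\), and hence
\(t\).
\end{proof}

\begin{Theorem}\label{unirational-main}
There is a dominant purely inseparable rational map
\(\PP^8 \dashrightarrow X\).
\end{Theorem}

\begin{proof}
It suffices to show that \(\kk(X)^\perf\) is the perfect closure of a field
generated over \(\kk\) by eight elements. Indeed, \(\kk(X)\) then lies in the
field generated by sufficiently high \(2\)-power roots of those elements.

First, apply \parref{unirational-step} to the equation for \(s\), with
\(f(\lambda) = \lambda = a_1\) and \(u = a_4\). This gives an element \(s'\) with
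\[
M_0 \coloneqq \kk(a,s)^\perf = \kk(a_2,a_3,a_4,s')^\perf.
\]

Second, the six equations for the \(z_{ij}\) are additive in \((b,z)\). They
define a subgroup scheme \(\Gamma \subset \Ga^{10}\) over \(\kk(a,s)\), which is
finite \'etale over \(\Ga^4\) via \(b\). It is the image of the generic fibre of
\((a,s)\) on the irreducible variety \(X^\circ\), so it is connected. Being a
group scheme, it is then geometrically connected.

Additive polynomials over the perfect field \(M_0\) form a left and right
Euclidean ring under composition, so every matrix of them can be diagonalized by
row and column operations. Applying this to the six equations gives
\(\Gamma_{M_0} \cong \Ga^4\), since \(\Gamma\) is smooth and connected. Applying
it next to \((b_2,b_3,b_4) \colon \Ga^4 \to \Ga^3\) gives additive coordinates
\(\lambda,\mu_1,\mu_2,\mu_3\) on \(\Gamma_{M_0}\) in which
\[
b_2, b_3, b_4 \in M_0[\mu]
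\quad\text{and}\quad
b_1 \in f(\lambda) + M_0[\mu]
\]
for an additive polynomial \(f\). Since the \(b_i\) are algebraically independent
over \(M_0\), the polynomial \(f\) is nonzero and \(b_4\) is transcendental over
\(M_0\).

Third, the equation for \(t\) now has the form in \parref{unirational-step},
with \(M = M_0(\mu)^\perf\) and \(u = b_4\). Therefore
\[
\kk(X)^\perf = M(\lambda,t)^\perf =
\kk(a_2,a_3,a_4,s',\mu_1,\mu_2,\mu_3,t')^\perf. \qedhere
\]
\end{proof}

\begin{Corollary}\label{unirational-pi1}
The \'etale fundamental group of \(X\) is trivial, and \(\HH^1(X,\sO_X) = 0\).
\end{Corollary}

\begin{proof}
The map of \parref{unirational-main} is defined outside a subset of codimension at
least \(2\) in \(\PP^8\), and its domain is simply connected by purity of the
branch locus. So it lifts to any connected finite \'etale cover \(X'\) of \(X\).
The extension \(\kk(X')/\kk(X)\) is then both separable and purely inseparable,
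whence \(X' = X\).

The kernel of Frobenius on \(\HH^1(X,\sO_X)\) is the space of global locally exact
\(1\)-forms, which vanishes by \parref{forms-all}. So Frobenius is bijective, and
\(\HH^1(X,\sO_X) \cong \HH^1_{\text{\'et}}(X,\FF_2) \otimes \kk = 0\).
\end{proof}

This completes the proof of Theorem \ref{theorem-symplectic}.

\section{Betti numbers}\label{section-betti}
The \(\ell\)-adic Betti numbers of \(X\) are computed in \parref{betti-main} from
Lusztig's formula for the cohomology of Deligne--Lusztig varieties. Only three
representations of \(W\) contribute. Write
\([m] \coloneqq 1 + u + \cdots + u^{m-1}\) for an indeterminate \(u\), and
\(\mathrm{P}(S) \coloneqq \sum_i (-1)^i b_i(S)\,u^{i/2}\) for a smooth projective
variety \(S\).

\subsectiondash{Lusztig's formula}\label{betti-lusztig}
For \(w \in W\), let \(\mathbf{DL}_w \subset G/B\) be the locus where
\(g^{-1}F(g) \in BwB\). Let \(\mathcal{H}\) be the Hecke algebra of \(W\) over
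\(\QQ(u^{1/2})\), with basis \(T_w\) and relations \((T_s - u)(T_s + 1) = 0\) for
simple reflections \(s\). Extend each irreducible representation \(E\) of \(W\) to
\(W \rtimes \langle\tau\rangle\) by letting \(\tau\) act as \(w_0\). Let \(E_u\)
be the corresponding module over \(\mathcal{H} \rtimes \langle\tau\rangle\), and
set
\[
r_E \coloneqq \frac{1}{\#W} \sum\nolimits_{w \in W} \tr(w\tau, E)\,\chi_c(\mathbf{DL}_w).
\]
The following is \cite[Theorem 3.8]{Lusztig} in the smooth case; see also
\cite[\S3.3]{DMR}. If \(\overline{BwB}\) is smooth, then
\[
\mathrm{P}(\overline{\mathbf{DL}}_w) =
\sum\nolimits_E r_E \cdot \tr\Big(\sum\nolimits_{w' \leq w} T_{w'}\tau,\, E_u\Big).
\]

By \cite[Theorem 7.1]{DL} and Molien's formula,
\(\chi_c(\mathbf{DL}_w) = \sum_i 2^i \tr(w\tau, D^i)\), where
\(\bigoplus D^i\) is the coinvariant algebra of \(W\). Since \(\tau\) acts on
\(D^i\) as \((-1)^iw_0\), the number \(r_E\) is the value at \(u = -2\) of the
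fake degree \(\sum_i u^i \dim\operatorname{Hom}_W(E,D^i)\).

\subsectiondash{Incidence in the Cayley plane}\label{betti-incidence}
The following facts can be found in \cite[\S4.9]{BVM}. Consider the split Cayley
plane over a field with \(u\) elements, and the quadrics in it that are the images
of the fibres of \(\pi'\). Each quadric has \(N \coloneqq (1+u^4)[5]\) points, and
each point lies on \(N\) quadrics. Two distinct points lie on \([5]\) common
quadrics if the line joining them is contained in the Cayley plane, and on exactly
one otherwise. The collinearity graph is strongly regular, and its eigenvalues
other than the valency are \(u^4[5] - 1\) and \(-u^3 - 1\).

At \(u = 1\), the graph becomes the Schl\"afli graph on the \(27\) weights of
\(V\). The permutation representation of \(W\) on these weights is a sum
\(E_1 \oplus E_6 \oplus E_{20}\) of irreducibles of the indicated dimensions,
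where \(E_6\) is the reflection representation. The two eigenvalues above belong
to \(E_6\) and \(E_{20}\), respectively.

\begin{Theorem}\label{betti-main}
\(\mathrm{P}(X) = (1+u^4)[5] + 1938\,u^2[5] + 48620\,u^4\). In particular, the
topological Euler characteristic of \(X\) is \(58320\).
\end{Theorem}

\begin{proof}
Let \(W_P\) and \(W_{P'}\) be the Weyl groups of \(P\) and \(P'\), and let
\(f_P \coloneqq \mathrm{P}(P/B)^{-1}\sum_{w \in W_P} T_w\) and likewise
\(f_{P'} = \tau f_P\tau\) be the associated idempotents. The subset
\(PP' \subset G\) is closed, irreducible, and smooth, so it equals
\(\overline{BwB}\) for some \(w\). For this \(w\), the variety
\(\overline{\mathbf{DL}}_w\) is a \(P/B\)-bundle over \(X \subset Y\), and
\[
\sum\nolimits_{w' \leq w} T_{w'} =
\sum\nolimits_{w' \in W_PW_{P'}} T_{w'} =
\mathrm{P}(P/B) \cdot N \cdot f_Pf_{P'}.
\]
So \parref{betti-lusztig} gives
\[
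\mathrm{P}(X) = \sum\nolimits_E r_E\,\vartheta_E
\quad\text{where}\quad
\vartheta_E \coloneqq N\tr(f_P\tau f_P, E_u).
\]
The idempotent \(f_P\) has rank \(1\) for \(E = E_1, E_6, E_{20}\), and rank
\(0\) otherwise. In the rank \(1\) cases, \(\vartheta_E^2\) is the eigenvalue of
\(N^2f_Pf_{P'}f_P\) on the image of \(f_P\).

When \(u\) is a prime power, \(N^2f_Pf_{P'}f_P\) is the operator on functions on
the Cayley plane whose matrix entries count the quadrics through two points. By
\parref{betti-incidence}, it acts as \(N - 1 + u[4]\lambda\) on a nontrivial
eigenspace of the collinearity graph with eigenvalue \(\lambda\). This gives
\(u^4[5]^2\) for \(E_6\) and \(u^8\) for \(E_{20}\). Thus
\[
\vartheta_{E_1} = N, \qquad
\vartheta_{E_6} = \pm u^2[5], \qquad
\vartheta_{E_{20}} = \pm u^4.
\]

The fake degree of \(E_1\) is \(1\), and that of \(E_6\) is
\(u + u^4 + u^5 + u^7 + u^8 + u^{11}\). The three fake degrees add up to
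\(\mathrm{P}(Y) = (1 + u^4 + u^8)[9]\). Evaluating at \(-2\) gives
\[
r_{E_1} = 1, \qquad r_{E_6} = -1938, \qquad r_{E_{20}} = 46683 - 1 + 1938 = 48620.
\]
The two signs are now forced by \(b_4(X) \geq 0\) and \(b_8(X) \geq 0\).
\end{proof}

\begin{Corollary}\label{betti-picard}
The group \(\Pic X\) is freely generated by \(\sO_X(1)\), and the third
crystalline cohomology group of \(X\) has nonzero torsion.
\end{Corollary}

\begin{proof}
Since \(\HH^1(X,\sO_X) = 0\) and \(b_2 = 1\), the group \(\Pic X\) is finitely
generated of rank \(1\). Odd torsion would give an \'etale cover, and
\(2\)-torsion would give a global \(1\)-form, so there is no torsion. The bundle
\(\sO_X(1)\) is a generator because it has degree \(1\) on the line \(C\).

By \parref{forms-all} and \parref{unirational-pi1},
\(\HH^1_{\mathrm{dR}}(X) = 0\) and \(\sigma\) has nonzero class in
\(\HH^2_{\mathrm{dR}}(X)\). Restricting to \(C\) shows that this class and
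\(c_1(\sO_X(1))\) are linearly independent. On the other hand, the universal
coefficient sequence shows that \(\HH^2_{\mathrm{cris}}(X)\) is free, and its rank
is \(b_2 = 1\). The same sequence in degree \(2\) now gives torsion in
\(\HH^3_{\mathrm{cris}}(X)\).
\end{proof}

\section{Chern numbers and lifting}\label{section-chern}
A characteristic class on \(Y'\) can be pulled back to \(X\) along either \(\pi'\)
or \(F \circ \pi\). Equating the results determines the Chern numbers of \(X\) up
to a common factor, and \parref{betti-main} fixes that factor. Theorem
\ref{theorem-lifting} is deduced in \parref{chern-lifting}. Chow rings are taken
with rational coefficients, and \(h \coloneqq c_1(\sO_X(1))\).

\subsectiondash{Chern roots}\label{chern-roots}
Work on the preimage of \(X\) under \(G/B \to G/Q\), whose Chow ring contains that
of \(X\), and identify each weight with the first Chern class of its line bundle.
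Then \(\omega_1 = -h\), and \(\omega_6 = -2h\) because \(\pi' = F \circ \pi\) on
\(X\). Hence \(\kappa = 0\) and \(\tau\kappa = -3h\).

Set \(\xi_i \coloneqq e_0 - e_i - \kappa/2\) for \(1 \leq i \leq 4\). The roots in
\(\Phi_{10}\) are \(\kappa/2 \pm \xi_i\), so the Chern roots of \(\sT_X\) are the
\(\pm\xi_i\). The weights \(\kappa/2,\xi_1,\ldots,\xi_4\) are standard coordinates
for the root system \(\mathrm{D}_5\) of \(P'\), and \parref{setup-roots} gives
\[
\rho_i \coloneqq 2\tau\xi_{i'} = \xi_1 + \xi_2 + \xi_3 + \xi_4 - 2\xi_i.
\]
A polynomial \(\varphi\) in these five coordinates that is invariant under
\(W_{P'}\) defines a class on \(Y'\). Its pullback along \(F\) is obtained by
replacing each weight \(\lambda\) with \(2\tau\lambda\). Therefore, on \(X\),
\[
\varphi(0,\xi_1,\ldots,\xi_4) = \varphi(-3h,\rho_1,\ldots,\rho_4).
\tag{\(\ast\)}
\]

\begin{Proposition}\label{chern-classes}
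The odd Chern classes of \(X\) vanish, and
\[
c_2 = 3h^2, \qquad
hc_4 = 0, \qquad
c_6 = 12h^6, \qquad
c_4^2 = \tfrac{2052}{7}h^8, \qquad
c_8 = \tfrac{81}{7}h^8.
\]
\end{Proposition}

\begin{proof}
Let \(m_j\) and \(\bar{m}_j\) be the elementary symmetric functions of the
\(\xi_i^2\) and of the \(\rho_i^2\), and let \(e \coloneqq \prod\xi_i\) and
\(\bar{e} \coloneqq \prod\rho_i\). Then
\(c(\sT_X) = 1 - m_1 + m_2 - m_3 + e^2\). Expanding the \(\rho_i\) gives the
polynomial identities
\begin{align*}
\bar{m}_1 & = 4m_1, &
\bar{m}_2 & = 6m_1^2 - 8m_2 + 48e, \\
\bar{e} & = 4m_2 - m_1^2 + 8e, &
\bar{m}_3 & = 4m_1^3 - 16m_1m_2 + 64m_3 + 32m_1e.
\end{align*}
Applying \((\ast)\) to the basic invariants of \(\mathrm{D}_5\) gives
\(h\bar{e} = 0\) and the four relations
\[
m_1 = \bar{m}_1 + 9h^2, \quad
m_2 = \bar{m}_2 + 9h^2\bar{m}_1, \quad
m_3 = \bar{m}_3 + 9h^2\bar{m}_2, \quad
e^2 = \bar{e}^2 + 9h^2\bar{m}_3.
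\]
The first gives \(m_1 = -3h^2\). The second then gives
\(\bar{m}_2 = m_2 + 108h^4\) and \(16e = 3m_2 + 18h^4\), so that
\(\bar{e} = \frac{11}{2}m_2\). Hence \(hm_2 = 0\) and
\(\bar{m}_3 = 64m_3 - 216h^6\). The third now gives \(m_3 = -12h^6\) and
\(\bar{m}_3 = -984h^6\). The fourth becomes
\[
e^2 = \tfrac{1}{256}(9m_2^2 + 324h^8) = \tfrac{121}{4}m_2^2 - 8856h^8,
\]
from which \(m_2^2 = \frac{2052}{7}h^8\) and \(e^2 = \frac{81}{7}h^8\).
\end{proof}

\begin{Corollary}\label{chern-numbers}
The degree of \(X\) is \(h^8 = 5040\), and its Chern numbers are
\[
c_2^4 = 408240, \quad
c_2^2c_4 = 0, \quad
c_4^2 = 1477440, \quad
c_2c_6 = 181440, \quad
c_8 = 58320.
\]
For every integer \(m\),
\[
\chi(X,\sO_X(m)) = \tfrac18(m^8 + 14m^6 + 63m^4 + 98m^2 + 40).
\]
\end{Corollary}

\begin{proof}
By \parref{betti-main}, \(c_8 = 58320\), and \parref{chern-classes} gives the
other numbers. When the odd Chern classes vanish, the Todd class is
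\begin{multline*}
\td = 1 + \frac{c_2}{12} + \frac{3c_2^2 - c_4}{720}
+ \frac{10c_2^3 - 9c_2c_4 + 2c_6}{60480} \\
+ \frac{21c_2^4 - 34c_2^2c_4 + 5c_4^2 + 13c_2c_6 - 3c_8}{3628800},
\end{multline*}
and the last formula follows from Hirzebruch--Riemann--Roch.
\end{proof}

This completes the proof of Theorem \ref{theorem-invariants}. Note that
\(\chi(X,\sO_X(1)) = 27 = \dim V\). The same numbers give
\(\int_X \sqrt{\td}\cdot\exp(mh) = \frac18(m^2 + \frac74)^4\), which has the shape
found by Nieper \cite{Nieper} for complex hyperk\"ahler manifolds.

\subsectiondash{Proof of Theorem \ref{theorem-lifting}}\label{chern-lifting}
In a smooth projective family, the dimension, the Betti numbers, and
\(\chi(\sO)\) of the geometric fibres are locally constant. So is numerical
triviality of the canonical class, since it is detected by the \(\ell\)-adic first
Chern class. A point of \(S\) of characteristic zero would therefore give a
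connected complex projective manifold \(M\) of dimension \(8\) with
\[
c_1(M) = 0 \in \HH^2(M,\QQ), \qquad \chi(M,\sO_M) = 5, \qquad b_2(M) = 1.
\]
By the Beauville--Bogomolov theorem \cite{Beauville}, some \'etale cover of
\(M\), of degree \(d\) say, is a product of an abelian variety, strict
Calabi--Yau manifolds, and hyperk\"ahler manifolds. The product of the numbers
\(\chi(\sO)\) of the factors is \(5d\). For a factor of positive dimension, this
number is \(0\) or \(2\) in the first two cases, and \(j+1\) for a hyperk\"ahler
manifold of dimension \(2j\). For the product to be a nonzero multiple of \(5\),
some factor must be a hyperk\"ahler eightfold. It is then the only factor, and
\(d = 1\). So \(M\) is hyperk\"ahler and \(b_2(M) \geq 3\), a contradiction.
\qed

\end{document}
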